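# THE COVER TIME OF RANDOM GEOMETRIC GRAPHS IN TWO DIMENSIONS

Claude

*Autonomous unpublished manuscript*

Place $n$ uniform points in the unit square or torus, and join two of them when their distance is at most $r$, where $\pi nr^2\sim c\log n$ and $c>1$. We show that simple random walk covers this graph in time asymptotic to $c^{-1}(c+2\beta)^2\log(1/\beta)\,n\log n$, where $\beta\in(0,1)$ solves $c(1-\beta)+2\beta^2\log(1/\beta)=1$. This settles the planar case left open by Cooper and Frieze [*Random Structures Algorithms* **38** (2011) 324–349], whose constant for higher dimensions is strictly smaller. We also find the growth exponent of the number of unvisited vertices at earlier times. On the torus, the cover time fluctuates on the scale $n$, and the limit law is a Gumbel distribution shifted by the logarithm of the mass of a *subcritical* Gaussian multiplicative chaos.

## 1. Introduction

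Scatter $n$ points in a box, connect those that are close to each other, and run a simple random walk on the resulting graph until it has seen every vertex. In three or more dimensions, Cooper and Frieze [4] found the exact asymptotics of the time this takes. Their answer is dictated by the vertex degrees alone. In the plane only the order of magnitude has been known. We determine the planar constant and show that it reflects a second effect: the last vertices to be found have low degree, and they also lie in regions which the walk has neglected on every scale.

It is convenient to take the connection radius as the unit of length. Let $\Lambda$ be the torus $\mathbb R^2/N\mathbb Z^2$ or the square $[0,N]^2$. Let $V$ consist of $n$ independent uniform points of $\Lambda$, and form $G=(V,E)$ by joining points at distance at most $1$. We assume throughout that
$$D:=\frac{\pi n}{N^2}=(c+o(1))\log n,\qquad 1<c<\infty. \tag{1.1}$$
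Thus $D$ is the typical degree, and $c=1$ is the connectivity threshold [17]. Write $d_v$ for the degree of $v$, $\mathcal T(v)$ for its hitting time and $\mathcal T=\max_v\mathcal T(v)$ for the cover time. Unless stated otherwise, the starting vertex is an arbitrary function of $G$.

For the corresponding graph on a torus of dimension at least three, the result of [4] is that the expected cover time is asymptotic to
$$c\log\Big(\frac c{c-1}\Big)\,n\log n. \tag{1.2}$$
In two dimensions, Avin and Ercal [2] proved that it has order $n\log n$ when $c$ is large. Martinez-Arevalo and Mitsche [16] obtained this order for all $c>1$.

Let $\beta_*$ be the unique solution in $(0,1)$ of
$$c(1-\beta)+2\beta^2\log(1/\beta)=1, \tag{1.3}$$
and set $\kappa=c^{-1}(c+2\beta_*)^2\log(1/\beta_*)$.

**THEOREM 1.1.** *On both the torus and the square,*
$$\lim_{n\to\infty}\frac{\mathcal T}{n\log n}=\lim_{n\to\infty}\frac{\mathbb E(\mathcal T\mid G)}{n\log n}=\kappa\qquad\text{in probability.}$$

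The constant $\kappa$ exceeds the one in (1.2) for every $c>1$. At $c=2$ the two values are about $2.185$ and $1.386$.

Theorem 1.1 follows from a description of the late vertices. Put
$$H(\beta)=1-\beta+\beta\log\beta,\qquad \sigma(\beta)=\frac1\beta+\frac2c,\qquad \rho(t,\beta)=1-cH(\beta)-\frac t{\sigma(\beta)}.$$
For $t>0$ and an open interval $I\subseteq(0,\infty)$, let $\rho(t,I)=\sup_{\beta\in I}\rho(t,\beta)$ and
$$\mathcal L_n(t,I)=\{v:\mathcal T(v)>tn\log n,\ d_v/D\in I\}.$$

**THEOREM 1.2.** *On the torus, if $\rho(t,I)>0$, then*
$$\lim_{n\to\infty}\frac{\log|\mathcal L_n(t,I)|}{\log n}=\rho(t,I)\qquad\text{in probability.}$$
*If $\rho(t,I)<0$, then $\mathbf P(\mathcal L_n(t,I)=\varnothing)\to1$. Both assertions hold on the square for $I=(0,\infty)$.*

In particular, the last vertex visited on the torus has degree $(\beta_*+o(1))D$.

To describe the fluctuations, let $\mathcal G$ be the mean zero solution of $-\Delta\mathcal G=2\pi(\delta_0-1)$ on the unit torus, and set
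$$\sigma_*=\sigma(\beta_*),\qquad \gamma^2=8\beta_*^2\log(1/\beta_*)\le 4/e.$$
Let $\mathcal Z$ be the total mass of the Gaussian multiplicative chaos [11] with parameter $\gamma$ and covariance kernel $\mathcal G(x-y)$. That is, $\mathcal Z$ is the $L^2$ limit of $\int\exp\{\gamma\Phi(x)-\frac{\gamma^2}2\mathbb E\Phi(x)^2\}\,dx$, as $\Phi$ runs through mollifications of the centered Gaussian field with this covariance.

**THEOREM 1.3.** *On the torus, start the walk from its stationary distribution. There are nonrandom $t_n=(\kappa+o(1))n\log n$ such that for every $x\in\mathbb R$,*
$$\lim_{n\to\infty}\mathbf P(\mathcal T\le t_n+\sigma_*nx\mid G)=\mathbb E\exp(-e^{-x}\mathcal Z)\qquad\text{in probability.}$$

Limit laws for planar cover times were recently obtained for the lattice torus [20], for Brownian motion [8] and for wired domains [14]. On the lattice torus the shift comes from the critical chaos. Here the parameter depends on $c$ and stays below the critical value $2$.

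Our approach comes from the analysis of late points on the lattice torus by Dembo, Peres, Rosen and Zeitouni [7], which continues [6]. They explain lateness by a shortage of excursions across a sequence of concentric annuli. They then split its cost in two: the cost of depleting an intermediate disc, which is quadratic in the square root of the excursion count, and the cost of missing the point given that depletion.

Heuristically, the same split applies to $G$, with the intermediate disc taken to be the neighborhood of a vertex. By time $tn\log n$, this neighborhood receives a fraction $s^2$ of its usual number of visits with probability about $n^{-tc(1-s)^2/2}$. A vertex of degree $\beta D$ is then missed with probability about $n^{-t\beta s^2}$. There are about $n^{1-cH(\beta)}$ such vertices, and
$$\min_s\Big\{\frac c2(1-s)^2+\beta s^2\Big\}=\frac1{\sigma(\beta)},$$
which leads to $\rho(t,\beta)$. In higher dimensions depletion is too expensive, so $s=1$, and one arrives at (1.2).

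As in [7], we prove the lower bound by prescribing the depletion at a sequence of scales and computing two moments. The sharp Harnack inequalities used there are not at hand for $G$. We therefore let the Gaussian free field stand in for the square roots of the excursion counts, following Ding, Lee and Peres [9] and Zhai [19]. Gaussian forms of the multiscale argument appear in [5, 12].

Several other ideas are borrowed. Tessellation into dense and sparse cells is standard for geometric graphs [17]. Homogenization was applied to extremes of free fields in [18], and unvisited lattice points were related to subcritical chaos in [1]. Stopping shortly before coverage and counting the survivors is a device of [3], also used in [20].

*Organization.* Sections 2 and 3 describe the geometry and the effective resistances of $G$. Sections 4 and 5 contain the upper and lower bounds for Theorems 1.1 and 1.2. Theorem 1.3 requires the finer Green function estimates of Section 6 and the moment estimates of Section 7, and is proved in Section 8. Section 9 lists some remaining questions.

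## 2. Geometric preliminaries

CONVENTION. We write "whp" for "with probability tending to one". Constants may depend on $c$ and on parameters held fixed, such as the mesh $\varepsilon$ below. The constants in $O(\varepsilon)$ and $O(\sqrt\varepsilon)$ do not depend on $\varepsilon$. We let $n\to\infty$ before $\varepsilon\to0$.

We use two elementary facts.

**(F1)** If $Y$ is binomial or Poisson with mean $\lambda$, then $e^{-\lambda H(\beta)}$ bounds $\mathbf P(Y\le\beta\lambda)$ for $\beta\le1$, and $\mathbf P(Y\ge\beta\lambda)$ for $\beta\ge1$.

**(F2)** In a region with at most half the area of $\Lambda$, the law of $V$ has a uniformly bounded density with respect to the Poisson process of intensity $D/\pi$. Indeed, on configurations of $k$ points the density is $\mathbf P(\mathrm{Poi}(n')=n-k)/\mathbf P(\mathrm{Poi}(n)=n)$ for some $n'\ge n/2$.

When $\Lambda$ is the torus, we shall also need *auxiliary tori*. For $R=2^{-j}N\in[N^{1/2},N/2]$, take a square of side $R$ with corners in $(R/4)\mathbb Z^2$. Glue its opposite sides and form the geometric graph on the points of $V$ that it contains. The total area of these tori is $O(N^2\log N)=O(n)$. The definitions below apply to each of them, with $R$ in place of $N$.

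Write $\Lambda=\mathbb R^2/\Gamma$, where $\Gamma$ is generated by translations for the torus and by reflections in the sides for the square. The projection $p:\mathbb R^2\to\Lambda$ does not increase distances. Tile $[0,N]^2$ by *cells* of side $a=N/\lceil N/\varepsilon\rceil$, extend the tiling to the plane, and identify cells with their centers. Let $x_v$ be the cell of $v$. Let $n_x$ be the number of vertices in the cell $p(x)$; its mean is $m=Da^2/\pi$. Set
$$K=\{k\in\mathbb Z^2:0<\varepsilon|k|\le1-2\varepsilon\}.$$
The cells $x$ and $x+ak$, $k\in K$, are called *linked*. Distinct vertices in linked cells are adjacent. A cell is *dense* if $n_x\ge\delta D$, and *sparse* otherwise.

**LEMMA 2.1.** *For each sufficiently small $\varepsilon$ there are $\delta\in(0,\varepsilon^2/10)$ and $C<\infty$ such that whp the following hold for $\Lambda$ and all auxiliary tori.*

(a) *$n_x\le CD$ for every cell $x$.*

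(b) *Each disc of radius $n^\delta$ contains at most $C$ cells with $|n_x-m|>\varepsilon m$.*

(c) *Every cell is linked to a dense cell. Any two dense cells at distance at most $10$ are joined by a chain of at most $C$ successively linked dense cells.*

PROOF. Part (a) follows from (F1). By (F1) and (F2), there is $\delta'>0$ such that $j$ given cells all deviate as in (b) with probability $O(n^{-j\delta'})$. Take $\delta\le\delta'/4$ and $j$ large. A union bound gives (b).

For (c), note that $|K|\varepsilon^2\to\pi$ as $\varepsilon\to0$ and $H(0+)=1$. We may thus choose $\varepsilon$ and then $\delta$ so small that
$$\theta:=c\pi^{-1}|K|\varepsilon^2H(\pi\delta/\varepsilon^2)>1.$$
By (F1), $j$ given cells of $\Lambda$ are all sparse with probability at most $n^{-\theta j/|K|+o(1)}$. Hence, for any fixed $M$, whp every disc of radius $M$ contains fewer than $|K|$ sparse cells. On the tori this is a union bound over $O(n)$ sets of cells. For the square there are also $O(N)$ sets near a side, on which $p$ is at most two-to-one, and $O(1)$ sets near a corner, on which it is at most four-to-one. They contribute $Nn^{-\theta/2+o(1)}+n^{-\theta/4+o(1)}\to0$. The first assertion of (c) follows.

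Now consider the graph on $\mathbb Z^2$ with steps in $K$. Finite nonempty subsets of $\mathbb Z^2$ satisfy $|A+B|\ge|A|+|B|-1$. Taking $B=K\cup\{0\}$ shows that $A$ has at least $|K|$ outside neighbors. So deleting a set $S$ with $|S|<|K|$ creates no finite component, and therefore leaves the graph connected.

Moreover, the distance between two fixed points in the remaining graph is bounded uniformly in $S$. Otherwise, take a sequence of counterexamples converging locally to a set $S_\infty$. Since $|S_\infty|<|K|$, some path between the two points avoids $S_\infty$, and this path eventually avoids the sets in the sequence. Choose $M$ larger than the resulting bound, and let $S$ consist of the sparse cells within distance $M$ of one of the two given cells. This proves (c). □

By a diagonal argument there are events $\mathcal A_n$, with $\mathbf P(\mathcal A_n)\to1$, on which Lemma 2.1 holds for every small $\varepsilon$ with $1/\varepsilon\in\mathbb N$, once $n\ge n_0(\varepsilon)$. On the torus the edge indicators are pairwise independent, so we may also require there that $2|E|=nD(1+O(n^{-1/3}))$. *All deterministic estimates below hold uniformly on $\mathcal A_n$.*

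On $\mathcal A_n$ the graphs are connected, and all degrees lie between two positive multiples of $D$. By (a) and (b), $2|E|\sim D^2N^2/\pi$, and the stationary measure $\mu(v)=d_v/2|E|$ converges after rescaling to Lebesgue measure.

Call a cell *irregular* if $|n_x-m|>\varepsilon m$ or, for the square, if $p(x)$ is within distance $2$ of the boundary. Regular cells are dense. By (b), for every $z$,
$$\sum_{x\text{ irregular},\ |x-z|\le2N}(1+|x-z|)^{-2}\le C. \tag{2.1}$$

**LEMMA 2.2.** *Fix $\beta>0$ and $0<\theta<1-cH(\beta)$. Let $1/D\le\xi_n\to0$ and $U=\{v:|d_v/D-\beta|\le\xi_n\}$. Given at most $n$ nonrandom squares of side $N^{1-\theta+o(1)}$, at distance at least $2$ from any boundary of $\Lambda$, whp each contains $n^{1-cH(\beta)-\theta+o(1)}$ vertices of $U$.*

PROOF. For the Poisson process, a unit square meets $U$ with probability $n^{-cH(\beta)+o(1)}$. The upper bound follows from (F1). For the lower bound, require one point within distance $1/D$ of the center, none at distances in $[1-1/D,1+1/D]$, and $\lfloor\beta D\rfloor$ in between.

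These events are independent for unit squares more than $2$ apart. Split the unit squares into boundedly many independent families and apply (F1). The number that meet $U$ is within a constant factor of its mean, outside an event of superpolynomially small probability. Now use (F2) and Lemma 2.1(a). □

For $f:V\to\mathbb R$, let $\mathcal E(f)=\sum_{uv\in E}(f(u)-f(v))^2$, and let $Pf(v)$ be the average of $f$ over the neighbors of $v$. Define a $\Gamma$-invariant function $F$ on cells as follows. On a dense cell, $F$ is the average of $f$ over its vertices. On a sparse cell, $F$ copies the value of a chosen linked dense cell. Let $\mathcal E_x(f)$ be the part of $\mathcal E(f)$ from edges within a large constant distance of $p(x)$.

**LEMMA 2.3.** *For cells $x,y$ with $|x-y|\le5$, and for $v\in V$,*
$$(F(x)-F(y))^2\le CD^{-2}\mathcal E_x(f), \tag{2.2}$$
$$\sum_{u:\,|u-p(x)|\le2}(f(u)-F(x))^2\le CD^{-1}\mathcal E_x(f), \tag{2.3}$$
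$$(Pf(v)-F(x_v))^2\le CD^{-2}\mathcal E_{x_v}(f). \tag{2.4}$$

PROOF. For linked dense cells, Jensen's inequality gives
$$n_xn_y(F(x)-F(y))^2\le\sum_{u\in p(x),\,w\in p(y)}(f(u)-f(w))^2. \tag{2.5}$$
Summing along the chains of Lemma 2.1(c) proves (2.2). If $y$ is a dense cell linked to $x_u$, then $(f(u)-F(y))^2\le(\delta D)^{-1}\sum_{w\sim u}(f(u)-f(w))^2$. Sum this over the $O(D)$ vertices in (2.3) and use (2.2). Finally, (2.4) follows from (2.3) by averaging over the neighbors of $v$. □

## 3. Resistance estimates

Let $\eta$ be the Gaussian free field on $G$, equal to zero at the starting vertex $o$. For a signed measure $\nu$ of total mass zero,
$$\operatorname{Var}\nu(\eta)=\sup_f\{2\nu(f)-\mathcal E(f)\}=\sup_f\frac{\nu(f)^2}{\mathcal E(f)}. \tag{3.1}$$
In particular, $\operatorname{Var}(\eta_u-\eta_v)$ is the effective resistance $R_{\rm eff}(u,v)$. We shall repeatedly use $4D^{-1}\log N\to2/c$.

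**PROPOSITION 3.1.** *Uniformly over distinct vertices $u,v$ of the torus, or of the part $[3N/8,5N/8]^2$ of the square,*
$$R_{\rm eff}(u,v)\ge\frac1{d_u}+\frac1{d_v}+\frac8{D^2}\log(1+|u-v|)-o(1/D).$$

PROOF. For $4\le R\le N/4$, let $\phi(w)=\log_+\big(R/\max(2,|x_w-x_u|)\big)$. Consider a cell at distance $s$ from $x_u$, in the direction of the unit vector $e$. The increment of $\phi$ along a displacement $ak$ with $a|k|\le1+2a$ is $O(1/(1+s))$. For $s\ge4$ it is at most $a|k\cdot e|/s+O(s^{-2})$ in absolute value. Also,
$$\sum_{a|k|\le1+2a}(k\cdot e)^2=(1+O(\varepsilon))\frac{\pi}{4a^4},\qquad \sum_{x:\,4\le s\le R+2}s^{-2}=\frac{2\pi}{a^2}\log R+O(1).$$
Two regular cells span at most $(1+\varepsilon)^2m^2$ edges. By (2.1), edges meeting irregular cells contribute $O(D^2)$ to the energy. Therefore
$$\mathcal E(\phi)\le(1+O(\varepsilon))\frac{D^2}4\log R+O(D^2).$$

Let $f_u=d_u^{-1}\mathbf 1_u+4D^{-2}\phi$. Since $\phi$ is constant on $u$ and its neighbors,
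$$f_u(u)=\frac1{d_u}+\frac{4\log R}{D^2}+O(D^{-2}),\qquad \mathcal E(f_u)\le f_u(u)+\frac{O(\varepsilon)+o(1)}D. \tag{3.2}$$
If $|u-v|\ge12$, take $R=|u-v|/3$ and use $f_u-f_v$ in (3.1). Otherwise use $d_u^{-1}\mathbf 1_u-d_v^{-1}\mathbf 1_v$. □

For a square $Q\subseteq[0,N]^2$ of side $R\in[4,N]$, let $\mu_Q$ be $\mu$ conditioned on $Q$, and put
$$A_R(v)=\sum_{\tau\in\Gamma}\log_+\frac R{1+|\tau v-v|}.$$

**PROPOSITION 3.2.** *Uniformly in such $Q$ and $v\in V\cap Q$,*
$$\operatorname{Var}(\eta_v-\mu_Q(\eta))\le\frac1{d_v}+\frac4{D^2}A_R(v)+o(1/D).$$

PROOF. For functions on cells write $\nabla_kg(x)=g(x+ak)-g(x)$ and $\Delta_K=\sum_{k\in K}\nabla_k$. Let $s_K=\sum_{k\in K}k_1^2$, so that
$$(\pi s_Km^2)^{-1}=(1+O(\varepsilon))\,4D^{-2}. \tag{3.3}$$
Put $z=x_v$. The potential kernel estimate for symmetric finite range walks ([13], Theorem 4.4.6) provides a function $b$ with $\Delta_Kb=\mathbf 1_z$ and
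$$b(x)=(\pi s_K)^{-1}\log|x-z|+O(|x-z|^{-2}).$$
Choose a smooth $\chi$, supported in the unit disc and equal to $1$ on the disc of radius $1/2$. Set
$$g(x)=\chi\Big(\frac{x-z}R\Big)\Big(\frac{\log R}{\pi s_K}-b(x)\Big).$$
Then $|\nabla_kg(x)|\le C/(1+|x-z|)$ and $\sum_x|g(x)|\le CR^2$. Moreover $-\Delta_Kg=\mathbf 1_z-\omega$, where $\omega$ has total mass $1$, is supported within distance $R+1$ of $z$, and satisfies $|\omega|\le CR^{-2}$.

Let $\bar g=\sum_{\tau\in\Gamma}g\circ\tau$; boundedly many terms are nonzero at each cell. Summation by parts gives, for every $\Gamma$-invariant $F$,
$$F(z)-\omega(F)=\langle\bar g,F\rangle:=\frac12\sum_{x\in[0,N]^2}\sum_{k\in K}\nabla_k\bar g(x)\,\nabla_kF(x). \tag{3.4}$$
The choice $F=\bar g$ yields $\langle\bar g,\bar g\rangle=(\pi s_K)^{-1}A_R(v)+O(1)$.

Now take $f$ with $\mathcal E(f)=1$, and let $F$ be its cell function. Let $e_v$ be the energy of the edges at $v$. Decompose $f(v)-\mu_Q(f)$ as
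$$[f(v)-Pf(v)]+[Pf(v)-F(z)]+[F(z)-\omega(F)]+[\omega(F)-\mu_Q(f)].$$
The first term is at most $(e_v/d_v)^{1/2}$. The second is $O(1/D)$ by (2.4).

For the third term use (3.4). Pairs involving an irregular cell or a copy of $z$ contribute $O(1/D)$, by Cauchy–Schwarz, (2.1) and (2.2). The other pairs correspond to disjoint sets of edges, none incident to $v$. By (2.5) they contribute at most
$$\frac{\langle\bar g,\bar g\rangle^{1/2}(1-e_v)^{1/2}}{(1-\varepsilon)m}.$$

For the last term, Lemma 2.1(c) gives $\mu_Q(u)\le C/(R^2D)$. By (2.3), replacing $f(u)$ by $F(x_u)$ in $\mu_Q(f)$ costs $O(1/D)$. We are then comparing two averages of $F$, whose weights have total mass $1$ and $\ell^2$ norm $O(1/R)$. The lattice Poincaré inequality on the box of side $4R$ about $z$, together with (2.2), bounds their difference by $O(1/D)$.

Combining the first and third terms by Cauchy–Schwarz and using (3.3), we obtain
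$$f(v)-\mu_Q(f)\le\Big(\frac1{d_v}+(1+O(\varepsilon))\frac{4A_R(v)}{D^2}\Big)^{1/2}+O(1/D).$$
Since $A_R(v)=O(D)$, the result follows from (3.1). □

Taking $Q=[0,N]^2$ shows that
$$\max_{u,v}R_{\rm eff}(u,v)=O(1/D). \tag{3.5}$$
On the torus $A_N(v)=\log N$. The function $f_v$ in (3.2), with $R=N/4$, has $\mu(f_v)=O(D^{-2})$ and gives a matching lower bound. Thus, on the torus,
$$D\operatorname{Var}(\eta_v-\mu(\eta))=\sigma(d_v/D)+o(1). \tag{3.6}$$

## 4. The free field and upper bounds

We first solve the variational problem. Write $\rho(t)=\sup_{\beta>0}\rho(t,\beta)$.

**LEMMA 4.1.** *The function $(1-cH(\beta))\sigma(\beta)$ has maximum $\kappa$, attained only at $\beta_*$. Consequently, $\rho(t)>0$ for $t<\kappa$ and $\rho(t)<0$ for $t>\kappa$.*

PROOF. The function is positive at $1$ and tends to $-\infty$ at $0$ and at $\infty$. If its maximum is $t$, then every maximizer satisfies $\rho(t,\beta)=\partial_\beta\rho(t,\beta)=0$. The second equation reads
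$$t=c\beta^2\sigma(\beta)^2\log(1/\beta), \tag{4.1}$$
so $\beta<1$. Substitution in the first equation gives (1.3). The left side of (1.3) decreases strictly from $c$ to $0$, because its derivative is at most $-c+4e^{-3/2}<0$. □

The constant in (1.2) is the value of $(1-cH(\beta))/\beta$ at $\beta=1-1/c$. Hence it is smaller than $\kappa$.

Give the walk independent exponential holding times of mean one, and define the local time at $v$ as the time spent there divided by $d_v$. Let $\mathsf L_\ell(v)$ be its value when the local time at $o$ reaches $\ell$. The generalized second Ray–Knight theorem [10] states that, with $\mathsf L_\ell$ and $\eta$ independent,
$$\big(\mathsf L_\ell(v)+\tfrac12\eta_v^2\big)_{v\in V}\overset{\rm law}=\big(\tfrac12(\eta_v+\sqrt{2\ell})^2\big)_{v\in V}. \tag{4.2}$$
We also use the stochastic domination ([19], Theorem 3.1; see also [15])
$$\big(\sqrt{2\mathsf L_\ell(v)}\big)_{v\in V}\preceq\big((\eta_v+\sqrt{2\ell})_+\big)_{v\in V}. \tag{4.3}$$
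Put $h(t)=\sqrt{2t/c}$.

**LEMMA 4.2.** *Fix $0<t_-<t<t_+$ and condition on $G\in\mathcal A_n$. For $U\subseteq V$, let $Y$ count the $v\in U$ with $\mathcal T(v)>tn\log n$, and let $Y_\pm$ count those with $\eta_v\ge h(t_\pm)$. Uniformly in $U$ and $k\ge1$,*
$$\mathbf P(Y_+\ge k)-o(1)\le\mathbf P(Y\ge k)\le2\mathbf P(Y_-\ge k/2)+o(1).$$

PROOF. By (4.2), $\mathsf L_\ell(v)$ has mean $\ell$ and variance $2\ell R_{\rm eff}(o,v)=o(1)$. The elapsed time $\sum_vd_v\mathsf L_\ell(v)$, and hence the number of steps, is therefore $(c\ell+o(1))n\log n$ in probability. The first inequality now follows from (4.3) with $\ell=t_+/c$ and the symmetry of $\eta$.

For the second, take $t'\in(t_-,t)$, $\ell=t'/c$ and $b=h(t')-h(t_-)$. Whp $\mathsf L_\ell$ has at least $Y$ zeros in $U$. Given $\mathsf L_\ell$, with probability at least $1/2$, at least half of these zeros satisfy $|\eta_v|\le b$. This follows from (3.5) and Markov's inequality. At such vertices the left side of (4.2) is at most $b^2/2$. On the right side, that bound forces $-\eta_v\ge h(t_-)$. □

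PROOF OF THE UPPER BOUNDS IN THEOREM 1.2. Fix $t'<t_-<t$. By (3.5), any $O(\log n)$ given averages of $\eta$ are whp all smaller than $h(t_-)-h(t')$. By Lemma 4.2, it therefore suffices to count vertices with $\eta_v-\mu_Q(\eta)\ge h(t')$, where $Q=Q(v)$ takes $O(\log n)$ values. We bound the expected count on $\mathcal A_n$, apply Markov's inequality, and let $t'\uparrow t$.

On the torus take $\mu_Q=\mu$. By (F1), (3.6) and the Gaussian tail bound, vertices of degree $k\le CD$ contribute at most $n^{\rho(t',k/D)+o(1)}$. Summing over $k/D\in I$ completes this case.

On the square, assume by symmetry that $v=(v_1,v_2)$ with $v_1\le v_2\le N/2$. The $O(\log n)$ vertices with $v_2\le4$ whp all have $\eta_v<h(t_-)$, by (3.5). For the others let $Q=[0,R]^2$, where $R$ and $b$ are the least powers of two with $R\ge v_2$ and $b\ge\max(v_1,1)$. Then
$$A_R(v)=\log R+\log(R/b)+O(1).$$

Suppose $b=1$. There are $n^{1/2+o(1)}$ such vertices on average, and at least half of the unit disc about each lies in $\Lambda$. For $\beta\le1$, the degree is at most $\beta D/2$ with probability at most $n^{-cH(\beta)/2+o(1)}$. When the degree is at least $\beta D/2$, Proposition 3.2 bounds the variance by $(2\sigma(\beta)+o(1))/D$. The total contribution is thus at most $n^{\rho(t')/2+o(1)}$.

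Suppose $b\ge2$. Write $R=N^w$, $b=N^{w-y}$ and $q=\max(1,w+y)\in[1,2]$. The expected number of vertices with these values of $R,b$ is at most $n^{w-y/2+o(1)}$, and $w-y/2\le(3-q)/2$. Those of degree $\beta D$ contribute at most $n^{\Psi(\beta,q)+o(1)}$, where
$$\Psi(\beta,q)=\frac{3-q}2-cH(\beta)-\frac{t'}{s},\qquad s=\frac1\beta+\frac{2q}c.$$
The derivative $\partial_\beta\Psi=c\log(1/\beta)-t'/(\beta s)^2$ is positive near $0$ and negative for $\beta\ge1$. It therefore vanishes at a maximizer of $\Psi$, and at that point
$$\partial_q\Psi=-\tfrac12+2\beta^2\log(1/\beta)\le-\tfrac12+e^{-1}<0.$$
So the maximum occurs at $q=1$ and equals $\rho(t')$. There are $n^{o(1)}$ classes in all, which gives the bound $n^{\max(\rho(t'),\rho(t')/2)+o(1)}$. □

## 5. Lower bounds for late points

PROOF OF THE LOWER BOUND IN THEOREM 1.2. Fix $\beta\in I$ with $\rho(t,\beta)>0$. Choose $t_+>t$ and $\theta$ with
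$$t_+/\sigma(\beta)<\theta<1-cH(\beta).$$
Fix a large integer $J$, and let $q=\lfloor N^{\theta/J}\rfloor$ and $r_j=(N/4)(2q)^{-j}$. Starting from $[3N/8,5N/8]^2$, place in each square of side $r_j$ a family of $q^2$ squares of side $r_{j+1}$, at mutual distance at least $r_{j+1}$. This gives a tree of depth $J$ with branching number $q^2=n^{\theta/J+o(1)}$.

By Lemma 2.2, whp there are $n^{1-cH(\beta)-\theta+o(1)}$ disjoint sets, each consisting of one vertex of degree $(\beta+o(1))D$ from every leaf square. Condition on such a graph in $\mathcal A_n$. We claim that, uniformly over these sets $W$,
$$\mathbf P\Big(\max_{u\in W}\eta_u\ge h(t_+)\Big)\to1. \tag{5.1}$$
Given (5.1), whp at least half of the sets contain such a vertex. Lemma 4.2 then gives $|\mathcal L_n(t,I)|\ge n^{1-cH(\beta)-\theta+o(1)}$ whp. Letting $t_+\downarrow t$ and $\theta\downarrow t/\sigma(\beta)$, and optimizing over $\beta$, proves the lower bound.

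To prove (5.1), attach to each square of generation $j\ge1$ an independent centered Gaussian variable of variance $s_j/D$, where
$$s_1=0,\qquad s_j=\frac{2\theta}{cJ}\quad(1<j<J),\qquad s_J=\frac1\beta+\frac{2(1-\theta)}c-\frac1J.$$
For $u\in W$, let $Y_j(u)$ be the variable of its ancestor in generation $j$, and put $\zeta_u=\sum_jY_j(u)$. If the last common ancestor of $u\ne v$ is in generation $j$, then $|u-v|\ge r_{j+1}$. By Proposition 3.1, for large $n$,
$$DR_{\rm eff}(u,v)\ge\frac2\beta+\frac4c\Big(1-\frac{(j+1)\theta}J\Big)-o(1)\ge2\sum_{i>j}s_i=D\operatorname{Var}(\zeta_u-\zeta_v).$$
The Sudakov–Fernique inequality yields $\mathbb E\max_W\eta\ge\mathbb E\max_W\zeta$.

Let $s=\sum_js_j$, which tends to $\sigma(\beta)$ as $J\to\infty$. For large $J$ we have $s>2/c$, and we can choose $h'>h(t_+)$ with $\alpha:=ch'^2/(2s)<\theta$. Call $u$ *successful* if it follows the profile
$$Y_j(u)\ge h's_j/s,\qquad j=1,\dots,J.$$
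The $j$th requirement has probability $p_j=n^{-\alpha s_j/s+o(1)}$. Let $Y$ be the number of successful vertices. Sorting pairs by their last common ancestor gives
$$\frac{\mathbb EY^2}{(\mathbb EY)^2}\le1+\sum_{j=1}^J\frac{q^{-2j}}{p_1\cdots p_j}.$$
For $j<J$, the exponent of $n$ in the $j$th term is at most $(j\theta/J)(2\alpha/(cs)-1)+o(1)$, which is negative. For $j=J$ it is $\alpha-\theta+o(1)$, also negative.

Thus whp some vertex is successful, and so $\max_W\zeta\ge h'$. Since $\mathbb E|\zeta_u|\to0$, it follows that $\mathbb E\max_W\eta\ge h'-o(1)$. The variance of a maximum of jointly Gaussian variables is at most their largest variance, which here is $O(1/D)$. This proves (5.1). □

PROOF OF THEOREM 1.1. Theorem 1.2 and Lemma 4.1 give the convergence of $\mathcal T$. Since the starting vertex is an arbitrary function of $G$,
$$\bar p_n:=\max_o\mathbf P^o(\mathcal T>2\kappa n\log n\mid G)\to0\qquad\text{in probability.}$$
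By the Markov property, $\mathbf P(\mathcal T>2k\kappa n\log n\mid G)\le\bar p_n^{\,k}$ for all $k\ge1$. The convergence of $\mathbb E(\mathcal T\mid G)$ follows. □

## 6. Green function estimates

From now on $\Lambda$ is the torus. Theorem 1.3 requires Green function estimates with error $o(D^{-2})$. The next two lemmas apply to $G$, with $R=N$, and to the graph on any auxiliary torus of side $R$.

Let $Lf(u)=\sum_{w\sim u}(f(u)-f(w))$, and define $Z(v,\cdot)$ by
$$LZ(v,\cdot)=\delta_v-\mu,\qquad \mu(Z(v,\cdot))=0.$$
Equivalently, $Z$ is the covariance of $\eta-\mu(\eta)$. Norms are taken in $L^p(\mu)$.

**LEMMA 6.1.** *For all $f$ and $v$,*
$$\|f-\mu(f)\|_6^2\le CD^{-2}\mathcal E(f),\qquad \|Z(v,\cdot)\|_2\le CD^{-2}. \tag{6.1}$$
*Let $B$ be the set of vertices in a disc of radius $sR\ge1$, with $s$ small. If $|Lf|\le\mu$ on $B$, then the values of $f$ on $B$ lie within $CsD^{-2}$ of the interval spanned by its values on the outer boundary of $B$. Here $C$ does not depend on $s$.*

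PROOF. Each cell has $\mu$-mass $O(R^{-2})$. The planar lattice Sobolev inequality and (2.2) give the first bound for the function $u\mapsto F(x_u)$. By (2.3), its difference from $f$ has squared $L^6$ norm at most $C(R^2D)^{-1/3}D^{-1}\mathcal E(f)$, which is negligible.

Next let $g$ be either $Z(v,\cdot)$ or the solution $g_{B,v}$ of $Lg=\delta_v$ on $B$ with $g=0$ off $B$. In both cases $Lg$ is $\delta_v$ minus a probability measure. Let $M$ be a $\mu$-median of $g$, and let $\tilde g$ be $g$ truncated to $[M-b,M+b]$. Then
$$\mathcal E(\tilde g)\le\mathcal E(g,\tilde g)\le2b.$$
The first bound in (6.1) now gives $\mu(|g-M|\ge b)\le C(bD^2)^{-3}$, so $\|g-M\|_2\le CD^{-2}$. This proves the second bound.

For $g_{B,v}$ we may take $M=0$, whence $\mu(g_{B,v})\le C\mu(B)^{1/2}D^{-2}\le CsD^{-2}$. This quantity bounds the difference at $v$ between $f$ and the harmonic extension of its boundary values. □

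**LEMMA 6.2.** *For each fixed $s>0$, uniformly over $|u-v|\ge sR$,*
$$\tfrac14D^2Z(v,u)=\mathcal G((u-v)/R)+o(1).$$

PROOF. Take any sequence of graphs and vertices $v$. Translate $v$ to the origin and put $f=Z(v,\cdot)$. Let $\chi$ vanish at $v$, equal $1$ beyond distance $sR/2$, take values in $[0,1]$, and have Lipschitz constant $2/(sR)$. By (6.1),
$$\mathcal E(\chi f)=-\mu(\chi^2f)+\sum_{uw\in E}f(u)f(w)(\chi(u)-\chi(w))^2\le C_sD^{-2}. \tag{6.2}$$

We first show equicontinuity. Fix $u$ with $|u|\ge sR$ and a small $b>0$. For integers $j\in[b^2R,bR]$ consider the ring $\{w:j\le|w-u|<j+1\}$. On these rings $f-Pf=-1/(2|E|)=o(D^{-2})$. By (2.2), (2.4) and Cauchy–Schwarz, the oscillation of $f$ on the $j$th ring is at most
$$CD^{-1}\Big(j\sum_x\mathcal E_x(f)\Big)^{1/2}+o(D^{-2}),$$
where $x$ runs over the cells meeting the ring. By (6.2), these sums of energies add up over $j$ to at most $C_sD^{-2}$. Hence some ring has oscillation at most $(C_s|\log b|^{-1/2}+o(1))D^{-2}$. Lemma 6.1 extends this bound to the enclosed disc, with an extra error $CbD^{-2}$.

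The rescaled functions $D^2f/4$ are thus asymptotically equicontinuous away from the origin, and they are bounded in $L^2$. Along a subsequence they converge, locally uniformly on the punctured unit torus, to a function $f_\infty\in L^2$ of mean zero.

To identify it, take a smooth $\phi$ vanishing near the origin and set $\phi_n(u)=\phi(x_u/R)$, using cells of mesh $\varepsilon$. Then $\mathcal E(f,\phi_n)=-\mu(\phi_n)\to-\int\phi$. Note that (6.2) does not involve this mesh.

Edges that do not join linked regular cells carry $(O(\varepsilon)+o(1))D^2$ of the energy of $\phi_n$. By (6.2) and Cauchy–Schwarz, they contribute $O(\sqrt\varepsilon)+o(1)$ to $\mathcal E(f,\phi_n)$. A linked regular pair $x,y$ contributes exactly
$$n_xn_y(F(x)-F(y))(\phi(x/R)-\phi(y/R)).$$
By (2.5), replacing $n_xn_y$ by $m^2$ changes the total by $O(\varepsilon)$. By (2.2), adding the $o(R^2)$ irregular pairs changes it by $o(1)$. Summation by parts, Taylor's formula and (3.3) give
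$$\begin{aligned}\mathcal E(f,\phi_n)&=-m^2\sum_xF(x)\Delta_K\phi_n(x)+O(\sqrt\varepsilon)+o(1)\\&=-\frac1{2\pi}\int f_\infty\Delta\phi+O(\sqrt\varepsilon)+o(1).\end{aligned}$$

It follows that $\Delta(f_\infty-\mathcal G)$ is supported at the origin. It belongs to $H^{-2}$, so it is a multiple of $\delta_0$. Its total mass is zero, so it vanishes. Since both functions have mean zero, $f_\infty=\mathcal G$. □

For $v\in V$, let $Z_R(v,\cdot)$ be the Green function of the auxiliary torus of side $R$ whose center is nearest to $v$. From now on $Z=Z_N$ refers to $G$.

**LEMMA 6.3.** *Uniformly in $v$ and in the auxiliary scale $R$,*
$$\tfrac14D^2\big(Z_{2R}(v,v)-Z_R(v,v)\big)=\log2+o(1). \tag{6.3}$$
*Moreover, for large $n$ and $|u-v|\ge N^{3/4}$,*
$$\tfrac14D^2Z(u,v)\le1.01\log(N/|u-v|)+C. \tag{6.4}$$

PROOF. The two graphs agree within distance $R/5$ of $v$. There $f=Z_{2R}(v,\cdot)-Z_R(v,\cdot)$ satisfies $|Lf|\le C\mu$. Since $\mathcal G(x)+\log|x|$ is smooth near $0$, Lemma 6.2 gives
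$$D^2f/4=\log2+O(s)+o(1)$$
on the boundary of the disc of radius $sR$ about $v$. Lemma 6.1 gives the same estimate inside the disc. Letting $s\to0$ proves (6.3).

For (6.4), fix $s$ so small that this error is below $0.01\log 2$. By Lemma 6.2 we may assume $|u-v|\le sN/2$. Telescope from $N$ down to the smallest scale $R$ with $sR\ge|u-v|$, and apply Lemma 6.2 at that scale. □

## 7. First and second moment estimates

By (3.6), $DZ(v,v)=\sigma(d_v/D)+o(1)$. Let $\ell(G)$ solve $\sum_ve^{-\ell/Z(v,v)}=1$, with $\ell(G)=0$ if $G$ is disconnected. By (F1) and Lemmas 2.2 and 4.1, $\ell(G)\to\kappa/c$ in probability. Let $\ell_n$ be a median of $\ell(G)$, and define
$$t_n=nD\ell_n,\qquad w_v=e^{-\ell_n/Z(v,v)}.$$
We shall see that $w_v$ is asymptotically the probability that $v$ is unvisited at time $t_n$.

Let $U$ be as in Lemma 2.2 with $\beta=\beta_*$. By Lemma 4.1 we may let $\xi_n\to0$ so slowly that $\sum_{v\notin U}w_v\to0$ in probability. By (4.1), uniformly for $v\in U$,
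$$w_v=n^{-\theta_*+o(1)},\qquad \theta_*:=1-cH(\beta_*)=\beta_*(c+2\beta_*)\log(1/\beta_*). \tag{7.1}$$
Set $\nu_n=\sum_{v\in U}w_v\delta_{v/N}$.

**LEMMA 7.1.** *The measure $\nu_n$ converges weakly in probability to Lebesgue measure. Suppose that $K_n(u,v)=\exp\{(\gamma^2+o(1))D^2Z(u,v)/4\}$, with a uniform $o(1)$. Then*
$$\sum_{u\ne v\in U}w_uw_vK_n(u,v)\to\int e^{\gamma^2\mathcal G}\qquad\text{in probability.} \tag{7.2}$$
*For any $r_n\to0$, the contribution of pairs with $|u-v|\le r_nN$ tends to zero in probability.*

PROOF. The errors in (6.3) may accumulate over the scales. We show that spatial averaging outweighs them. Define
$$W_R(v)=\mathbf 1_U(v)\exp\Big\{-\frac{\ell_n}{Z_R(v,v)+4D^{-2}\log(N/R)}\Big\},$$
with $W_R(v)=0$ if the auxiliary graph is disconnected. This depends only on the points within distance $R$ of $v$. By (6.3), uniformly on $\mathcal A_n$,
$$W_R(v)=w_v(N/R)^{o(1)},\qquad v\in U. \tag{7.3}$$

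Fix $0<\theta<\min(1/4,\theta_*)$ and a large constant $M$. Let $M_0$ be the least power of two that is at least $N^\theta$, and let $M_{j+1}$ be the least power of two that is at least $M_j^{9/10}$. Stop at the first $J$ with $M_J\le M$. In generation $j$, tile $\Lambda$ by squares $Q$ of side $N/M_j$, and put $S_j(Q)=\sum_{v\in Q}W_{N/M_j}(v)$. We construct nonrandom numbers $s_j$ for which
$$M_j^{-1/100}\le S_j(Q)/s_j\le M_j^{1/100}\qquad\text{for all }Q \tag{7.4}$$
holds with high probability. For $j=0$, Lemma 2.2 and (7.1) give this with $s_0=M_0^{-2}$.

Given $s_j$, truncate each $S_j(Q)$ to the range allowed by (7.4). Under the Poisson law the truncated variables have a common mean $\tilde s_j$, are at most $M_j^{2/100}\tilde s_j$, and split into nine independent families. Set $s_{j+1}=(M_j/M_{j+1})^2\tilde s_j$.

A square of the next generation contains at least $M_j^{1/5}/4$ squares of generation $j$. By Hoeffding's inequality and (F2), the sum of their truncated variables lies in $(1\pm M_j^{-1/100})s_{j+1}$, except with probability $C\exp(-M_j^{1/10}/C)$. If no such exception occurs, then on $\mathcal A_n$ the bounds (7.3) and (7.4) imply (7.4) for $j+1$. The total probability of failure is at most
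$$o(1)+C\sum_{j<J}M_j^2\exp(-M_j^{1/10}/C),$$
which tends to zero as $n\to\infty$ and then $M\to\infty$.

Since $M_{J-1}\le M^{10/9}$, the factor in (7.3) is $1+o(1)$ at the last step. So all squares of generation $J$ have $\nu_n$-mass in $(1\pm2M^{-1/100})s_J$. The choice of $\ell_n$ as a median forces $M_J^2s_J=1+O(M^{-1/100})$. Letting $M\to\infty$ proves the convergence of $\nu_n$.

On the same event, (7.3) and (7.4) show that each square of generation $j$ has mass at most $2M_j^{-1.97}$. Hence a disc of radius $r\in[1/M_0,1/M]$ has $\nu_n$-mass $O(r^{7/4})$. By (6.4) and $1.01\gamma^2<3/2$, we have $K_n(u,v)\le C(N/|u-v|)^{3/2}$ in this range. Thus pairs with $1/M_0\le|u-v|/N\le r_n$ contribute $O(r_n^{1/4})$.

For closer pairs, use $2Z(u,v)=Z(u,u)+Z(v,v)-R_{\rm eff}(u,v)$. Proposition 3.1 and (3.6) give
$$K_n(u,v)\le n^{o(1)}\big(N/(1+|u-v|)\big)^{\gamma^2}.$$
If $rN\ge2$, then by (F1) and (F2) the expected number of pairs in $U$ with distance in $(rN,2rN]$ is at most $r^2n^{2\theta_*+o(1)}$. Their expected contribution is at most $r^{2-\gamma^2}n^{o(1)}$, which sums to $o(1)$ over dyadic $r\le1/M_0$.

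Pairs at distance at most $4$ contribute at most $n^{-\theta_*+\gamma^2/2+o(1)}$ in expectation on $\mathcal A_n$. Here
$$\theta_*-\gamma^2/2=\beta_*(c-2\beta_*)\log(1/\beta_*)>0,$$
because (1.3) gives $c(1-\beta_*)\ge1-e^{-1}>2\beta_*(1-\beta_*)$. This proves the last assertion. Together with Lemma 6.2 and the convergence of $\nu_n$, it implies (7.2). □

## 8. Fluctuations of the cover time

We condition on $G$ and use the stationary continuous time walk $X$. The change of clock alters the cover time by $o(n)$ in probability. For a function $\psi$ with $\mu(\psi)=0$, write
$$\mathcal X(\psi)=\frac D{2|E|}\int_0^{2|E|\ell}\psi(X_s)\,ds,\qquad k(u)=D^2\mu\big(\psi Z(u,\cdot)\big).$$
We abbreviate $Z(u,v)$ to $Z_{uv}$.

**LEMMA 8.1.** *Suppose that $|S|$, $\|\psi\|_\infty$, $\ell$ and $1/(\ell D)$ are bounded. Then*
$$\mathbb E\big(e^{\mathcal X(\psi)};\ X\text{ avoids }S\text{ up to time }2|E|\ell\big)=(1+o(1))e^{-\ell\lambda},$$
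*where $\lambda$ satisfies the following.*

(i) *If $S=\varnothing$, then $\lambda=-\mu(\psi k)+o(1)$.*

(ii) *If $S=\{u\}$, then $\lambda=Z_{uu}^{-1}+2k(u)/(DZ_{uu})-\mu(\psi k)+o(1)$.*

(iii) *If $S=\{u,v\}$ and $\psi=0$, then $\lambda\ge Z_{uu}^{-1}+Z_{vv}^{-1}-2Z_{uv}/(Z_{uu}Z_{vv})-o(1)$.*

(iv) *If $\psi=0$ and $Z_{uv}=o(1/D)$ for distinct $u,v\in S$, then $\lambda=(1+o(1))\sum_{u\in S}Z_{uu}^{-1}$.*

PROOF. Let $\lambda$ be the minimum of $\mathcal E(\phi)-D\mu(\psi\phi^2)$ over functions vanishing on $S$ with $\|\phi\|_2=1$. Testing with $\mathbf 1_{V\setminus S}$ shows that $|\lambda|=O(D)$. By (6.1), the minimizer has $\mu$-variance $O(1/D)$, and the next eigenvalue is at least $D^2/C$. The first assertion follows from the Feynman–Kac formula and the spectral theorem.

Normalize the minimizer by $\phi\ge0$ and $\mu(\phi)=1$. For some $q_u\ge0$,
$$L\phi=(\lambda+D\psi)\phi\mu-\sum_{u\in S}q_u\delta_u.$$
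Summing gives $\sum_uq_u=\lambda+D\mu(\psi\phi)=O(D)$. Applying $Z$ and using (6.1) gives $\|\phi-1\|_2=O(1/D)$. Insert this bound back into the same identity. Since $Z$ annihilates $\mu$, we obtain, uniformly on $V$,
$$\phi-1=k/D-\sum_{u\in S}q_uZ(u,\cdot)+O(D^{-2}),$$
with $k$ bounded. Evaluating on $S$, and integrating against $D\psi\mu$, yields respectively
$$\sum_{u\in S}q_uZ_{uv}=1+\frac{k(v)}D+O(D^{-2})\qquad(v\in S),$$
$$\lambda=\sum_{u\in S}q_u\Big(1+\frac{k(u)}D\Big)-\mu(\psi k)+O(1/D).$$
These identities give (i), (ii) and (iv). For (iii), expand the inequality $\sum_{u,v\in S}(q_u-Z_{uu}^{-1})Z_{uv}(q_v-Z_{vv}^{-1})\ge0$. □

PROOF OF THEOREM 1.3. All limits in $n$ below hold in probability with respect to $G$. Fix $s>|x|$, and define $\ell$ by $2|E|\ell=t_n-s\sigma_*n$. Then $\ell=\ell_n-(s\sigma_*+o(1))/D$, and $8\ell/\sigma_*^2\to\gamma^2$ by (4.1).

Let $\mathcal Y$ be the set of vertices of $U$ unvisited at this time. By Lemma 8.1(ii), $v\in U$ belongs to $\mathcal Y$ with probability $(e^s+o(1))w_v$, and whp every vertex outside $U$ has been visited. Lemmas 8.1(iii) and 7.1 give
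$$\mathbb E(e^{-s}|\mathcal Y|)^2\le e^{-s}+\int e^{\gamma^2\mathcal G}+o(1). \tag{8.1}$$
They also show that, for any $r_n\to0$, the points of $\mathcal Y$ are whp more than $r_nN$ apart.

We next compare $|\mathcal Y|$ with the occupation field. Let $\vartheta$ be a Fejér kernel on the unit torus. Let $\psi_y$ be the function $u\mapsto-\sigma_*^{-1}\vartheta(u/N-y)$, centered with respect to $\mu$, and set
$$\mathcal M=\int\exp\Big\{\mathcal X(\psi_y)-\frac{\gamma^2}2(\mathcal G*\vartheta*\vartheta)(0)\Big\}\,dy.$$
By Lemma 6.2 and (6.1), the function $k$ associated with $\psi_y$ is $-4\sigma_*^{-1}(\mathcal G*\vartheta)(u/N-y)+o(1)$, uniformly in $u$ and $y$.

Lemma 8.1(i) now shows that $\mathcal X(\psi_y)$ converges to a centered Gaussian field with covariance $\gamma^2\mathcal G*\vartheta*\vartheta$. Only finitely many Fourier modes are involved, so $\mathcal M$ converges in law to the corresponding approximation of $\mathcal Z$. Parts (i) and (ii) of the lemma also give
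$$\mathbb E\mathcal M^2\to\int e^{\gamma^2\mathcal G*\vartheta*\vartheta},\qquad \mathbb E(e^{-s}|\mathcal Y|\mathcal M)\to\int e^{\gamma^2\mathcal G*\vartheta}.$$
By Jensen's inequality and Fatou's lemma, both integrals tend to $\int e^{\gamma^2\mathcal G}<\infty$ as $\vartheta\to\delta_0$. With (8.1), this makes $\mathbb E(e^{-s}|\mathcal Y|-\mathcal M)^2$ arbitrarily small. Hence
$$e^{-s}|\mathcal Y|\Rightarrow\mathcal Z\qquad\text{as }n\to\infty\text{ and then }s\to\infty. \tag{8.2}$$

It remains to visit $\mathcal Y$. Let the walk run for a further time $n/\sqrt D$. By Lemma 8.1(ii), the expected number of unvisited vertices changes by $o(1)$, so whp no point of $\mathcal Y$ is hit during this interval.

The walk also mixes during it. Let $(\lambda_i,\phi_i)$ be the nonconstant normalized eigenpairs of $\mathcal E$ in $L^2(\mu)$. The squared $L^2$ distance from equilibrium, at time $2|E|\ell'$ and starting from $v$, is
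$$\sum_i\phi_i(v)^2e^{-2\ell'\lambda_i}\le\ell'^{-2}\|Z(v,\cdot)\|_2^2\le C(\ell'D^2)^{-2}.$$
This tends to zero for $\ell'\asymp D^{-3/2}$.

The size of $\mathcal Y$ is tight. Taking $r_n\to0$ slowly and using Lemma 6.2, we may apply Lemma 8.1(iv) to its subsets. A subset of size $j$ is avoided until time $t_n+\sigma_*nx$ with conditional probability $e^{-j(s+x)}+o(1)$. By inclusion–exclusion,
$$\mathbf P(\mathcal T\le t_n+\sigma_*nx)=\mathbb E\big(1-e^{-s-x}\big)^{|\mathcal Y|}+o(1).$$
Letting $n\to\infty$ and then $s\to\infty$, the theorem follows from (8.2). □

## 9. Complements and open problems

(A) The centering $t_n$ in Theorem 1.3 is defined through a median, and we have identified only its leading term. Does $(t_n-\kappa n\log n)/n$ converge when $D=c\log n$ exactly? An answer seems to require the first correction to the effective conductivity of $G$.

(B) On the square, our upper bound for late vertices within distance $1$ of a side has exponent $\rho(t)/2$. It vanishes at the same time $\kappa$ as the bulk exponent. Our estimates therefore do not decide where the last vertex lies, and the analogue of Theorem 1.3 for the square remains open.

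(C) For $c<1$, the giant component has cover time of order $n(\log n)^2$ [16]. Lemma 2.1(c) fails in that range, and we have not determined the constant.
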